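\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\widetilde{g}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title[Negative curvature on total spaces of tangent bundles]{Negatively curved K\"ahler--Einstein metrics on total spaces of tangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

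\begin{abstract}
We prove that the tangent bundle of any complete Riemannian manifold with pinched negative sectional curvature carries a complete K\"ahler--Einstein metric with pinched negative sectional curvature. Hence negatively pinched Riemannian, K\"ahler, and K\"ahler--Einstein manifolds realize exactly the same homotopy types and fundamental groups. We also show that the tangent bundle of an arbitrary manifold carries a complete K\"ahler--Einstein metric with pinched negative holomorphic bisectional curvature.
\end{abstract}

\subjclass[2020]{32Q05, 32Q20, 53C25, 53C55}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main results}
Since the work of Mostow--Siu \cite{MS} and the problem list of Yau \cite{Yau82}, much effort has gone into finding K\"ahler manifolds of negative sectional curvature, and into explaining why they are so much rarer than Riemannian ones. We write $K(g)$ for the sectional curvature of a metric $g$, and $BI(g)$ for the holomorphic bisectional curvature when $g$ is K\"ahler. We call $g$ \emph{negatively pinched} if it is complete and $-C_2\le K(g)\le -C_1<0$ for some constants $C_1,C_2$. All manifolds are connected and have real dimension at least two.

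Three groups of results form the background.

(1) Riemannian examples are plentiful. Besides the locally symmetric ones, there are the closed manifolds of Gromov--Thurston \cite{GT} and Ontaneda \cite{Ont}. By Anderson \cite{And}, every vector bundle over a closed negatively curved manifold is an example as well.

(2) The K\"ahler examples that we know with infinite fundamental group are built from the ball, through quotients, branched covers \cite{MS,ST} and disk bundles \cite{HCW}. There are also strong obstructions. By Carlson--Toledo \cite{CT}, a closed real hyperbolic manifold of dimension at least three does not have the fundamental group of a compact K\"ahler manifold. Jost--Yang \cite{JY} extended this to strictly quarter-pinched manifolds and to Zariski open subsets of compact K\"ahler manifolds.

(3) Einstein examples are scarcer still. Bland \cite{Bland} treated Thullen domains, and Hao--Chen--Wang--Zhang \cite{HCWZ} studied disk bundles over K\"ahler--Einstein bases. Guenancia--Hamenst\"adt \cite{GH} obtained compact K\"ahler--Einstein examples among branched covers of ball quotients. In the real case, Fine--Premoselli \cite{FP} and Hamenst\"adt--J\"ackel \cite{HJ} found Einstein metrics on specially chosen Gromov--Thurston manifolds.

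These results lead to a realization problem.

\begin{question}\label{mainq}
Which homotopy types, and in particular which fundamental groups, occur among negatively pinched K\"ahler manifolds? Which occur among negatively pinched K\"ahler--Einstein manifolds?
\end{question}

We have not seen Question \ref{mainq} recorded as a formal conjecture. It is the counterpart for complete manifolds of the questions behind (2) and (3). To our knowledge it was open even without the Einstein condition, for instance for infinite groups with property (T).

In this paper we show that neither the K\"ahler condition nor the Einstein equation imposes any restriction. Our starting point is the work of Wu--Yang \cite{WY}. They apply the Calabi ansatz \cite{Cal79} on holomorphic vector bundles over a compact K\"ahler manifold with $BI<0$, and they reduce the sign of the curvature to the monotonicity of one function of the fiber norm. We carry this idea over to a bundle whose base has no complex structure at all, the tangent bundle of a Riemannian manifold.

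\begin{theorem}\label{main1}
Let $(N,g)$ be a negatively pinched Riemannian manifold. Then the total space $X$ of $TN$ admits a complex structure and a negatively pinched K\"ahler--Einstein metric $\g$, for which the zero section is a totally geodesic Lagrangian submanifold. Given $\gamma>0$, we can arrange that the induced metric on $N$ is $e^{\gamma}$-bi-Lipschitz to a constant multiple of $g$. If $N$ is compact, then $X$ is Stein.
\end{theorem}

A negatively pinched manifold is \emph{convex cocompact} if its fundamental group is finitely generated and an orbit map into the universal cover is a quasi-isometric embedding.

\begin{corollary}\label{groups}
The following classes realize the same homotopy types, and hence the same fundamental groups:
\begin{enumerate}
\item[(i)] negatively pinched Riemannian manifolds;
\item[(ii)] negatively pinched K\"ahler manifolds;
\item[(iii)] negatively pinched K\"ahler--Einstein manifolds.
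\end{enumerate}
The same is true if each class is restricted to its convex cocompact members.
\end{corollary}

Theorem \ref{main1} produces the following examples.

(1) Every closed negatively curved manifold is homotopy equivalent to a convex cocompact Einstein manifold of twice its dimension. This covers all the manifolds of \cite{GT} and \cite{Ont}, including the strictly quarter-pinched ones to which the obstruction of \cite{JY} applies.

(2) A torsion-free cocompact lattice in $Sp(m,1)$, $m\ge2$, or in $F_{4(-20)}$ is the fundamental group of a convex cocompact K\"ahler--Einstein manifold. These groups have property (T), so each of their isometric actions on a complex hyperbolic space has a fixed point \cite{BHV}.

(3) Every finitely generated torsion-free nilpotent group occurs in class (i) (see \cite{BK}), hence in class (iii). By contrast, a discrete nilpotent group of complex hyperbolic isometries is virtually of step at most two.

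(4) If $g$ is negatively pinched, so is $dt^2+\cosh^2(t)\,g$ on $\R\times N$. Thus the homotopy type of $N$ is realized in every complex dimension at least $\dim_{\R}N$.

For the bisectional curvature no hypothesis on $N$ is needed.

\begin{theorem}\label{main2}
For any smooth manifold $N$, the total space of $TN$ admits a complex structure and a complete K\"ahler--Einstein metric $\g$ with $-C_2\le BI(\g)\le -C_1<0$. In particular, every countable group is the fundamental group of such a manifold.
\end{theorem}

\begin{remark}
Complete K\"ahler metrics with negative bisectional curvature on large classes of Stein manifolds were constructed by Bakkacha \cite{Bak} and Broder--Gaussier \cite{BG}. Those constructions do not impose the Einstein equation, and they do not control the sign of the sectional curvature.
\end{remark}

Both theorems follow from a quantitative statement about thin disk bundles. We use the following hypothesis.

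\begin{itemize}
\item \textbf{Assumption (A)}: $(N,g)$ is a complete Riemannian manifold of dimension $n\ge2$, and there are constants $C_0,L>0$ with $|\nabla^k\Rm|\le C_0L^k\,k!$ on $N$ for all $k\ge0$.
\end{itemize}

No lower bound on the injectivity radius is required. Every complete metric of bounded curvature can be approximated by metrics satisfying (A), see Lemma \ref{smoothing}. Under (A), the disk bundle
\[
X_\e=\{v\in TN:\ |v|<\e\}
\]
has a natural complex structure for small $\e$, which we recall in Section \ref{sec2}.

\begin{proposition}\label{thin}
Suppose that $(N,g)$ satisfies Assumption (A). For all small $\e>0$, the manifold $X_\e$ has a complete K\"ahler metric $\g_\e$ with $\Ric(\g_\e)=-\g_\e$ and the following properties. Here $c_n>0$ depends only on $n$.
\begin{enumerate}
\item The zero section is totally geodesic and Lagrangian, and its induced metric is $c_n\e^{-2}(g+O(\e^2))$.
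\item The curvature of $\g_\e$ is bounded, and $BI(\g_\e)$ is bounded above by a negative constant, uniformly in $\e$.
\item We have
\begin{equation}\label{limitK}
\lim_{\e\to0}\ \e^{-2}\sup_{X_\e}K(\g_\e)=\frac{1}{c_n}\,\sup_N K(g).
\end{equation}
\end{enumerate}
\end{proposition}

The complex structure on $X_\e$ is due to Guillemin--Stenzel \cite{GS} and Lempert--Sz\H{o}ke \cite{LS}. Potentials depending only on $|v|$ were used there by Stenzel \cite{Ste} for Ricci-flat metrics, and by Kan \cite{Kan} over real hyperbolic space. For compact $N$, the existence of a complete K\"ahler--Einstein metric on $X_\e$ goes back to Cheng--Yau \cite{CY80}. What is new is the sign of its curvature.

As $\e\to0$, the rescaled $X_\e$ converges to the tube over the unit ball of $\R^n$, with the K\"ahler--Einstein metric found by Calabi \cite{Cal75}. A monotone quantity in the style of \cite{WY} shows that this model has $K\le0$. It also shows that, up to a phase, the only flat planes are those tangent to the real core. On these planes the sign is decided at order $\e^2$. We prove that the correction needed to solve the Einstein equation does not contribute to that term, so the sign is the sign of $K(g)$.

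\subsection{Further discussions}
The manifolds $X_\e$ have infinite volume. Our results therefore say nothing about the realization problem for compact K\"ahler manifolds, or about Einstein metrics on $N$ itself. By \eqref{limitK}, the pinching ratio of $\g_\e$ tends to zero with $\e$.

\begin{question}
Given a closed negatively curved manifold, what is the best pinching ratio of a complete K\"ahler manifold homotopy equivalent to it?
\end{question}

A simply connected negatively pinched K\"ahler manifold need not be a bounded domain \cite{OAI}. The same question for K\"ahler--Einstein metrics is raised in \cite{GH}, and our examples provide test cases.

\begin{question}
If $N$ is negatively pinched and $\e$ is small, is the universal cover of $X_\e$ biholomorphic to a bounded domain?
\end{question}

The paper is organized as follows. Section \ref{sec2} sets up the Calabi ansatz on $X_\e$. In Section \ref{sec3} we correct it to a K\"ahler--Einstein metric and study the zero section. Section \ref{sec4} contains the proofs of the main results. The model metric is analyzed in Appendix \ref{model}, which is independent of the other sections apart from formulas \eqref{secformula} and \eqref{biformula}.

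\section{K\"ahler geometry on total spaces of tangent bundles}\label{sec2}

A K\"ahler form $\ii\,\g_{j\bar k}dz^j\wedge d\bar z^k$ corresponds to the Riemannian metric $2\re(\g_{j\bar k}dz^j\otimes d\bar z^k)$. We identify a $(1,0)$ vector $V$ with the real vector $V+\overline V$. Let $\mathcal R(V,W)$ denote the sectional curvature of the real plane spanned by $V,W$, multiplied by the squared area of their parallelogram. In any $(1,0)$ frame,
\begin{equation}\label{secformula}
\mathcal R(V,W)=\sum R_{i\bar jk\bar l}Z^{ij}Z^{kl},\qquad Z^{ij}=\ii\,\big(V^i\overline{W^j}-W^i\overline{V^j}\big).
\end{equation}
In particular $\mathcal R(e^{\ii\alpha}V,e^{\ii\alpha}W)=\mathcal R(V,W)$ for real $\alpha$, and
\begin{equation}\label{biformula}
\mathcal R(V,W)+\mathcal R(V,\ii W)=4R(V,\overline V,W,\overline W).
\end{equation}

Until the end of the proof of Proposition \ref{thin}, $(N,g)$ satisfies Assumption (A). We use \textbf{the following convention}: the word ``bounded'' and the symbol $O(\cdot)$ refer to constants depending only on $n,C_0,L$, the order of differentiation, and the compact set under consideration. They never depend on $\e$ or on a point of $N$.

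Let $\rho(v)=|v|^2$ and $\iota(v)=-v$ on $TN$. The next lemma is the construction of \cite{GS,LS}. We include a proof because we need uniform estimates on a noncompact manifold.

\begin{lemma}[adapted coordinates]\label{charts}
There are $\delta_0>0$ and a complex structure on a neighborhood of $X_{\delta_0}$ in $TN$ with the following properties. For each $q\in N$ and each orthonormal frame at $q$, there is a local biholomorphism $\Psi$ from $\{z=x+\ii y\in\C^n:|z|<\delta_0\}$ into this neighborhood, with
\[
\Psi(x)=\exp_q(x)\in N,\qquad \Psi(\ii y)=y\in T_qN,\qquad \Psi(\bar z)=\iota\Psi(z).
\]
In the coordinates $z$, the following hold, where $g_{jk}(x)$ are the coefficients of $\exp_q^*g$.
\begin{enumerate}
\item All derivatives of $\rho$ are bounded, $\rho=|y|^2+O(|z|^4)$, and $\rho$ is strictly plurisubharmonic. On $\{y=0\}$ we have $\rho=0$, $d\rho=0$ and $2\rho_{j\bar k}=g_{jk}$.
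\item $\rho^{j\bar k}\rho_j\rho_{\bar k}=2\rho$.
\item There is an $\iota$-invariant function $f$ on $X_{\delta_0}$, independent of the chart, with $\ddb f=-\ddb\log\det(\rho_{j\bar k})$. All its derivatives are bounded, and $f=f_2(y)+O(|z|^3)$ for a bounded quadratic form $f_2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{charts}]
\emph{Step 1.} Let $\mathsf R(x)$ be the curvature tensor at $\exp_q(x)$, written in the frame obtained by parallel transport along $t\mapsto\exp_q(tx)$. By Taylor's formula along this geodesic and (A),
\[
\mathsf R(x)=\sum_{k\ge0}\frac1{k!}(\nabla^k\Rm)_q(x,\dots,x),\qquad |x|<1/L.
\]
This series defines a bounded holomorphic function $\mathsf R(z)$ on $|z|<1/(2L)$. Solve the matrix Jacobi equation
\[
J''(t)+\mathsf R(tz)(J(t),z)z=0,\qquad J(0)=0,\quad J'(0)=I.
\]
Then $J(1)^TJ(1)$ is a holomorphic extension $g_{jk}(z)=\delta_{jk}+O(|z|^2)$ of $g_{jk}(x)$. From now on we shrink the ball by uniform amounts without comment.

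\emph{Step 2.} Let $\Exp$ be the exponential map of the holomorphic metric $g_{jk}(z)$. For small $s,v\in\R^n$ put $E(s,v)=\Exp_s(\ii v)$. The Christoffel symbols are $O(|z|)$, so
\begin{equation}\label{Eexp}
E(s,v)=s+\ii v+O\big((|s|+|v|)|v|^2\big).
\end{equation}
By the Cauchy estimates, $E$ is a real-analytic diffeomorphism on a ball of uniform size, and all derivatives of $E$ and $E^{-1}$ are bounded. Moreover $E(s,0)=s$ and $E(s,-v)=\overline{E(s,v)}$. Since geodesics through the origin are straight lines, $E(0,v)=\ii v$. Define $\Psi=d\exp_q\circ E^{-1}$, regarding $(s,v)$ as a tangent vector at $s$.

Two such charts are related, near a common point of $N$, by a germ of an isometry between real-analytic metrics. This germ is real-analytic. Its holomorphic extension preserves the complexified metrics, so it intertwines the two maps $E$ for small $v$. The two induced complex structures therefore agree near the zero section. They are real-analytic tensors, so they agree along the whole fiber disks. This defines the complex structure.

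\emph{Step 3.} We have $\rho=g_{jk}(s)v^jv^k$. By \eqref{Eexp}, $\rho=g_{jk}(x)y^jy^k+O(|z||y|^3)$, which gives (1).

Let $\sigma(z,w)$ be the holomorphic extension of the squared distance of the metric $g_{jk}$. The identities
\[
\sigma(\Exp_sv,\Exp_s(-v))=4g_{jk}(s)v^jv^k,\qquad g^{jk}(z)\,\sigma_{z^j}\sigma_{z^k}=4\sigma
\]
hold for real arguments, hence for complex ones. The first gives $\rho(z)=-\frac14\sigma(z,\bar z)$. Put $Y^k=\frac12g^{jk}\sigma_{z^j}$. The second identity and its derivative in $w^l$ read $Y^k\sigma_{z^k}=2\sigma$ and $Y^k\sigma_{z^kw^l}=\sigma_{w^l}$. At $w=\bar z$ they become $Y^k\rho_k=2\rho$ and $Y^k\rho_{k\bar l}=\rho_{\bar l}$. This proves (2).

Finally set
\[
f=\log|\det g_{jk}(z)|-\log\det(2\rho_{j\bar k}).
\]
Under a change of chart both determinants are multiplied by the squared modulus of the Jacobian. So $f$ is well defined near the zero section, and then on $X_{\delta_0}$ by analyticity. The first term is pluriharmonic. By (1), $f$ vanishes on $\{y=0\}$. Also $f(\bar z)=f(z)$, so $df$ vanishes there too. Hence the $2$-jet of $f$ at the origin involves only $y$, and (3) follows.
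\end{proof}

We mostly use the \emph{rescaled coordinates} $\zeta=\xi+\ii\eta=z/\e$, and we write $\rho_\e=\rho/\e^2$. By Lemma \ref{charts} and Taylor's formula, for every $k$ we have
\begin{equation}\label{rescaled}
\rho_\e=|\eta|^2+O(\e^2),\qquad \e^{-2}f=f_2(\eta)+O(\e)\qquad\text{in }C^k\text{ on bounded sets}.
\end{equation}
Thus the natural model for $X_\e$ is the tube
\[
T=\{\xi+\ii\eta\in\C^n:\ |\eta|<1\}.
\]
By Calabi \cite{Cal75} (see also \cite{CY82}), there is a function $U\in C^\infty[0,1)$ such that $U(|\eta|^2)$ has positive definite Hessian, tends to $+\infty$ as $|\eta|\to1$, and has Hessian determinant $e^U$. The last condition means
\begin{equation}\label{ODE}
(2U')^{n-1}(2U'+4tU'')=e^{U},\qquad 0\le t<1.
\end{equation}
Put $\omega_T=\ddb\, U(|\eta|^2)$ and $c_n=U'(0)$. The following facts are proved in Appendix \ref{model}.

\begin{proposition}[the model]\label{modelprop}
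The function $U$ and the metric $\omega_T$ satisfy:
\begin{enumerate}
\item $U'>0$ and $U''>0$. As $\delta\to0$, the functions $s\mapsto U(1-\delta s)-U(1-\delta)$ converge to $-(n+1)\log s$ in $C^\infty_{loc}(0,\infty)$.
\item $\mathcal R_T(V,W)\le0$. Suppose equality holds and $V,W$ are linearly independent over $\R$. Then the base point has $\eta=0$, and $(V,W)=e^{\ii\alpha}(V_0,W_0)$ with $\alpha\in\R$ and with $V_0,W_0$ tangent to $\{\eta=0\}$.
\item $BI(\omega_T)<0$.
\end{enumerate}
\end{proposition}

Our Calabi ansatz on $X_\e$ is the K\"ahler form
\begin{equation}\label{ansatz}
\omega_\e=\ddb\, U(\rho_\e).
\end{equation}
By Lemma \ref{charts}(2) and \eqref{ODE}, its determinant in the coordinates $z$ is
\[
\e^{-2n}(U')^{n-1}(U'+2\rho_\e U'')\det(\rho_{j\bar k})=(2\e^2)^{-n}e^{U(\rho_\e)}\det(\rho_{j\bar k}).
\]
Therefore
\begin{equation}\label{ricci}
\Ric(\omega_\e)=-\omega_\e+\ddb f.
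\end{equation}

\section{K\"ahler--Einstein metrics on thin disk bundles}\label{sec3}

The first lemma uses the scaling method at strictly pseudoconvex points (see \cite{Kle,Pin}), with attention to uniformity in $\e$.

\begin{lemma}[uniformly bounded geometry]\label{bdd}
There are $\e_1>0$ and $r_1\in(0,1)$ such that the following hold for $\e\le\e_1$.
\begin{enumerate}
\item Each point of $X_\e$ is the image of the center under a local biholomorphism from a ball of fixed radius in $\C^n$ to $X_\e$. In these charts $\omega_\e$ is uniformly equivalent to the Euclidean metric, and all derivatives of its coefficients and of $\e^{-2}f$ are bounded.
\item $K(\omega_\e)\le-\frac1{3(n+1)}$ on $\{|v|\ge r_1\e\}$.
\end{enumerate}
In particular $\omega_\e$ is complete and has bounded curvature.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bdd}]
Let $v\in T_qN$ with $|v|=r\e$. For a suitable frame at $q$, the vector $v$ is the point $\zeta_0=(\ii r,0,\dots,0)$, and $\rho_\e(\zeta_0)=r^2$.

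Suppose first that $r\ge\frac12$, and put $\delta=1-r^2$. Let $w^1$ be the holomorphic quadratic polynomial vanishing at $\zeta_0$ for which $\rho_\e-r^2-\re w^1$ agrees to second order with the Levi form of $\rho_\e$ at $\zeta_0$. By \eqref{rescaled}, $dw^1(\zeta_0)=-2\ii r\,d\zeta^1+O(\e^2)$, and the Levi form is $\frac12|d\zeta|^2+O(\e^2)$. So for small $\e$ we can choose linear combinations $w'=(w^2,\dots,w^n)$ of $\zeta^2,\dots,\zeta^n$ such that the Levi form equals $|dw'|^2$ on the kernel of $dw^1(\zeta_0)$. The map $\zeta\mapsto w$ is a change of coordinates on a ball of uniform size, with bounded derivatives in both directions, and
\[
\rho_\e=r^2+\re w^1+|w'|^2+O(|w^1||w|+|w|^3).
\]
Substitute $w=(\delta\hat w^1,\sqrt\delta\,\hat w')$ with $|\hat w|\le\frac14$. For small $\delta$ and every $k$,
\[
1-\rho_\e=\delta\big(1-\re\hat w^1-|\hat w'|^2+O(\sqrt\delta)\big)\qquad\text{in }C^k.
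\]
By Proposition \ref{modelprop}(1), as $\delta\to0$,
\[
U(\rho_\e)-U(1-\delta)\longrightarrow-(n+1)\log\big(1-\re\hat w^1-|\hat w'|^2\big)
\]
in every $C^k$ norm, uniformly in $\e$ and $q$. The limit is a potential of the complex hyperbolic metric with Einstein constant $-1$, whose sectional curvature is at most $-\frac1{2(n+1)}$. The maps $\hat w\mapsto\zeta$ have bounded derivatives, so \eqref{rescaled} bounds $\e^{-2}f$ in these charts. This proves (1) and (2) for $r\ge r_1$, once $r_1$ is close enough to $1$.

For $r\le r_1$ we use the coordinates $\zeta$ on the ball of radius $(1-r_1)/2$ about $\zeta_0$. These balls lie in a fixed compact subset of $T$. There $\omega_\e=\omega_T+O(\e^2)$ in every $C^k$ norm by \eqref{rescaled}, and (1) follows after decreasing $\e_1$.

By (1), unit speed geodesics extend for a uniform time from every point. Hence $\omega_\e$ is complete.
\end{proof}

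Applied to $N=\R^n$, Lemma \ref{bdd} shows that $\omega_T$ is complete with bounded curvature.

Let $\|\cdot\|_{k,\alpha}$ be the H\"older norms on $X_\e$ defined by $\omega_\e$ and its Levi-Civita connection, with $\alpha=\frac12$. They are uniformly equivalent to the suprema of the Euclidean H\"older norms over the charts of Lemma \ref{bdd}. The next lemma is a perturbative case of the Cheng--Yau theorem \cite{CY80}.

\begin{lemma}[the Einstein correction]\label{correction}
For small $\e$ there is a smooth $\iota$-invariant function $\phi_\e$ on $X_\e$ with $\|\phi_\e\|_{5,\alpha}=O(\e^2)$ and
\begin{equation}\label{MA}
(\omega_\e+\ddb\phi_\e)^n=e^{\phi_\e+f}\,\omega_\e^n.
\end{equation}
The form $\omega_\e+\ddb\phi_\e$ defines a complete K\"ahler metric $\g_\e$ with $\Ric(\g_\e)=-\g_\e$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{correction}]
Let $\Delta=\operatorname{tr}_{\omega_\e}\ddb$. Given $F\in C^{3,\alpha}$, solve $(\Delta-1)\phi=F$ with zero boundary values on an exhaustion by smooth bounded domains. By the maximum principle the solutions are bounded by $\sup|F|$. Interior Schauder estimates in the charts of Lemma \ref{bdd} yield a limit $GF$ on $X_\e$ with
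\[
\|GF\|_{5,\alpha}\le C\|F\|_{3,\alpha},
\]
where $C$ is independent of $\e$. It is the only bounded solution, by the Omori--Yau maximum principle \cite{Yau75}.

Put $\mathcal N(\phi)=\log\big((\omega_\e+\ddb\phi)^n/\omega_\e^n\big)-\Delta\phi$. For $\phi_1,\phi_2$ in a small ball of $C^{5,\alpha}$ of uniform radius,
\[
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{3,\alpha}\le C\big(\|\phi_1\|_{5,\alpha}+\|\phi_2\|_{5,\alpha}\big)\|\phi_1-\phi_2\|_{5,\alpha}.
\]
Equation \eqref{MA} is $\phi=G(f-\mathcal N(\phi))$, and $\|f\|_{3,\alpha}=O(\e^2)$. So for small $\e$ the right-hand side is a contraction of a ball of radius $O(\e^2)$. Let $\phi_\e$ be its fixed point, which is smooth by elliptic regularity.

The antiholomorphic map $\iota$ preserves $f$ and the Riemannian metric of $\omega_\e$. It therefore commutes with the contraction and fixes $\phi_\e$. The new metric is uniformly equivalent to $\omega_\e$, hence complete. It is Einstein by \eqref{ricci} and \eqref{MA}.
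\end{proof}

Combining \eqref{rescaled} with Lemma \ref{correction}, we obtain in rescaled coordinates
\begin{equation}\label{close}
\g_\e=\g_T+O(\e^2)\qquad\text{in }C^3\text{ on each compact subset of }T,
\end{equation}
where $\g_T$ is the Riemannian metric of $\omega_T$.

The zero section is the fixed point set of the antiholomorphic isometry $\iota$ of $\g_\e$. So it is totally geodesic and Lagrangian. Let $h_\e$ be its induced metric. The correction $\phi_\e$ has the same order $\e^2$ as the curvature of $h_\e$ that we want to compute. The next lemma shows that it nevertheless does not affect the leading term.

\begin{lemma}[curvature of the zero section]\label{core}
We have $h_\e=c_n\e^{-2}(g+O(\e^2))$. Moreover, uniformly over all $2$-planes $\Pi$ tangent to $N$,
\begin{equation}\label{coreK}
K(h_\e)(\Pi)=\frac{\e^2}{c_n}K(g)(\Pi)+o(\e^2).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{core}]
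By Lemma \ref{charts}(1), in rescaled coordinates
\begin{equation}\label{hformula}
(h_\e)_{jk}(\xi)=c_n\,g_{jk}(\e\xi)+2\re\frac{\partial^2\phi_\e}{\partial\zeta^j\partial\bar\zeta^k}(\xi).
\end{equation}
This gives the first assertion.

For \eqref{coreK}, take any sequence $\e\to0$ and any sequence of points $q_\e\in N$ with frames. It suffices to prove the estimate at $q_\e$ along a subsequence. In the rescaled charts at $q_\e$, the functions $\e^{-2}\phi_\e$ are bounded by a single constant, and they are bounded in $C^{5,\alpha}$ on each compact subset of $T$. After passing to a subsequence they converge in $C^5_{loc}(T)$ to a bounded function $\psi$. We may also assume that the quadratic forms $f_2$ converge to some $f_\infty$.

Divide the equation $(\Delta-1)\phi_\e=f-\mathcal N(\phi_\e)$ by $\e^2$. Since $\mathcal N(\phi_\e)=O(\e^4)$, \eqref{rescaled} gives
\[
(\Delta_T-1)\psi=f_\infty(\eta)\qquad\text{on }T.
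\]
This equation is invariant under translations in $\xi$. By the Omori--Yau maximum principle on $(T,\omega_T)$, it has at most one bounded solution. Hence $\psi$ depends only on $\eta$.

It follows that the last term of \eqref{hformula} equals $\e^2(\text{constant}+o(1))$ in $C^2$ near $\xi=0$. At $\xi=0$ we thus have
\[
h_\e=c_nI+O(\e^2),\qquad \partial h_\e=O(\e^2),\qquad \partial^2h_\e=c_n\e^2\,\partial^2g(0)+o(\e^2).
\]
In coordinates, the $(4,0)$ curvature tensor is a fixed linear combination of second derivatives of the metric, plus terms quadratic in its first derivatives. Its components for $h_\e$ at the origin are therefore $c_n\e^2\Rm_g(q_\e)+o(\e^2)$. Dividing by $c_n^2+O(\e^2)$ gives \eqref{coreK}.
\end{proof}

\section{Negatively curved K\"ahler--Einstein metrics on total spaces}\label{sec4}

\begin{proof}[Proof of Proposition \ref{thin}]
Lemma \ref{correction} provides $\g_\e$, and (1) was proved in Section \ref{sec3}. By Lemmas \ref{bdd} and \ref{correction}, the curvature of $\g_\e$ is bounded, and for small $\e$
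\begin{equation}\label{outer}
K(\g_\e)\le-\frac1{4(n+1)}\qquad\text{on }\{|v|\ge r_1\e\}.
\end{equation}
By \eqref{biformula}, $BI(\g_\e)$ has a uniform negative upper bound on this set.

Any other point is $\zeta=\ii\eta$, with $|\eta|\le r_1$, in the rescaled chart centered at its base point. By \eqref{close}, the curvature tensors satisfy
\begin{equation}\label{expand}
\mathcal R_\e=\mathcal R_T+\e^2\mathcal E_\e
\end{equation}
on a neighborhood of this compact set of values of $\zeta$, where the coefficients of $\mathcal E_\e$ are bounded in $C^1$. Proposition \ref{modelprop}(3) now completes the proof of (2).

We turn to (3). Put $\kappa=\sup_NK(g)/c_n$. Since the zero section is totally geodesic, Lemma \ref{core} gives
\begin{equation}\label{lower}
\sup K(\g_\e)\ge\kappa\e^2+o(\e^2).
\end{equation}
For the opposite inequality, take any sequence $\e\to0$. Choose points of $X_\e$ and $\g_\e$-orthonormal pairs $V_\e,W_\e$ at these points with
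\[
\mathcal R_\e(V_\e,W_\e)\ge\sup K(\g_\e)-\e^3.
\]
By \eqref{lower}, the lower limit of the left-hand side is at least $0$. So by \eqref{outer} the chosen points have coordinates $\ii\eta_\e$ with $|\eta_\e|\le r_1$. Pass to a subsequence such that $\eta_\e\to\eta$, $V_\e\to V$ and $W_\e\to W$. The pair $V,W$ is orthonormal for $\g_T$, and \eqref{expand} gives $\mathcal R_T(V,W)\ge0$.

By Proposition \ref{modelprop}(2), we get $\mathcal R_T(V,W)=0$, $\eta=0$, and $(V,W)=e^{\ii\alpha}(V_0,W_0)$ with $V_0,W_0$ tangent to the zero section. We now use, in turn, the inequality $\mathcal R_T\le0$, the $C^1$ bound on $\mathcal E_\e$, and the equality $\mathcal R_T|_0(V,W)=0$:
\begin{align*}
\mathcal R_\e|_{\ii\eta_\e}(V_\e,W_\e)
&\le\e^2\,\mathcal E_\e|_{\ii\eta_\e}(V_\e,W_\e)\\
&=\e^2\,\mathcal E_\e|_{0}(V,W)+o(\e^2)\\
&=\mathcal R_\e|_0(V,W)+o(\e^2).
\end{align*}
By \eqref{secformula}, $\mathcal R_\e|_0(V,W)=\mathcal R_\e|_0(V_0,W_0)$. The pair $V_0,W_0$ is tangent to the totally geodesic zero section, and it is $h_\e$-orthonormal up to $O(\e^2)$. So Lemma \ref{core} bounds the last quantity above by $\kappa\e^2+o(\e^2)$. Every sequence $\e\to0$ has a subsequence along which this holds. Together with \eqref{lower}, this proves \eqref{limitK}.
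\end{proof}

To remove Assumption (A) we quote known results on the Ricci flow.

\begin{lemma}[smoothing]\label{smoothing}
Let $(N,g)$ be complete with bounded sectional curvature, and let $\gamma>0$. There is a metric $g'$ satisfying Assumption (A) with
\[
e^{-\gamma}g\le g'\le e^{\gamma}g,\qquad \sup K(g')\le\sup K(g)+\gamma.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smoothing}]
By Shi \cite{Shi}, there is a complete Ricci flow $g(t)$ on a short time interval with $g(0)=g$ and uniformly bounded curvature. In particular $e^{-Ct}g\le g(t)\le e^{Ct}g$. By Kapovitch \cite{Kap}, $\sup K(g(t))\le\sup K(g)+Ct$. Bando's estimate \cite{Ban}, in the local form due to Kotschwar \cite{Kot}, states that for small $t>0$ and all $k\ge0$
\[
t^{k/2}|\nabla^k\Rm(g(t))|\le C\,M^k\,(k+1)!,
\]
with constants depending only on the dimension, the time interval and the curvature bound. Since $(k+1)!\le2^kk!$, we may take $g'=g(t)$ for a small $t>0$.
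\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume $\gamma<-\sup K(g)$. Lemma \ref{smoothing} gives a metric $g'$ satisfying (A) with $\sup K(g')<0$. Apply Proposition \ref{thin} to $g'$. For small $\e$, the K\"ahler--Einstein metric $\g_\e$ is complete with bounded curvature, and $\sup K(\g_\e)<0$ by \eqref{limitK}. Radial rescaling of the fibers identifies $X_\e$ with $TN$. The statements about the zero section follow from Proposition \ref{thin}(1). If $N$ is compact, then $U(\rho_\e)$ is a strictly plurisubharmonic exhaustion, so $X_\e$ is Stein.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Class (iii) is contained in (ii), and (ii) is contained in (i). If $N$ belongs to (i), then the manifold $X$ of Theorem \ref{main1} belongs to (iii) and retracts onto $N$ by a deformation.

The universal cover of the zero section is a complete, connected, totally geodesic submanifold of the universal cover of $X$. By the Cartan--Hadamard theorem its inclusion preserves distances. Its metric is bi-Lipschitz to the lift of $g$. So an orbit map that is a quasi-isometric embedding for $N$ remains one for $X$.
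\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Greene \cite{Gre}, every manifold has a complete metric of bounded curvature. Apply Lemma \ref{smoothing} and Proposition \ref{thin}(2). For the last assertion, recall that every countable group is the fundamental group of a smooth manifold.
\end{proof}

\appendix

\section{The $O(n)$-invariant K\"ahler--Einstein metric on the tube over a ball}\label{model}

Here we prove Proposition \ref{modelprop}. The metric is Calabi's \cite{Cal75}, and we make no priority claim for its curvature. We give the whole computation because Section \ref{sec4} needs the exact set of flat planes.

\subsection{The monotone quantity}
Write $\Phi(\eta)=U(|\eta|^2)=u(r)$ with $r=|\eta|$, and let $H=D^2\Phi$. We use the momentum coordinates $p=\nabla\Phi$. The function $\tau=|p|=u'(r)$ increases from $0$ to $\infty$, because $u$ is strictly convex and unbounded. Set
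\[
a=2U'=\frac{u'}r,\qquad \lambda=u'',\qquad b=\frac{U''}{(U')^2},\qquad \theta=\frac a\lambda .
\]
These are smooth radial functions of $p\in\R^n$. The eigenvalues $a,\lambda$ of $H$ are positive, and
\begin{equation}\label{Hform}
H_{ik}=a\,\delta_{ik}+b\,p_ip_k,\qquad \lambda=a+b\tau^2,\qquad 1-\theta=\frac{b\tau^2}\lambda .
\end{equation}
The function $\chi=1-\theta^{-1}=-2tU''/U'$ is our counterpart of the function $\chi$ of Wu--Yang \cite{WY}. It vanishes at the origin, and we will see that it is strictly decreasing.

Let a dot denote $\tau\,d/d\tau$. From $da/dr=(\lambda-a)/r$ and $d\tau/dr=\lambda$ we get
\begin{equation}\label{adot}
\dot a=a(1-\theta)=\theta b\tau^2.
\end{equation}
Equation \eqref{ODE} says $\log\lambda+(n-1)\log a=u$. Since $\dot u=\tau^2/\lambda$, differentiation gives
\begin{equation}\label{ldot}
\dot\lambda=\tau^2\big(1-(n-1)b\big).
\end{equation}
Comparing with $\lambda=a+b\tau^2$ and $\theta=a/\lambda$, we find
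\begin{equation}\label{system}
\dot b=1-(n+1+\theta)b,\qquad \dot\theta=-\theta\,\frac{\tau^2}\lambda\,(1-nb).
\end{equation}
At $\tau=0$ we have $\theta=1$ and $\dot b=0$, so $b(0)=\frac1{n+2}$. Put
\[
B=b+\dot b=1-(n+\theta)b.
\]

\begin{lemma}[monotonicity]\label{mono}
For $\tau>0$,
\[
0<b<\frac1{n+1},\qquad 0<\theta<1,\qquad \dot\theta<0,\qquad \dot b>0,\qquad 0<B<\frac1n .
\]
As $\tau\to\infty$, we have $\theta\to0$ and $b\to\frac1{n+1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mono}]
We know $\theta>0$. By \eqref{system}, $\dot b>0$ wherever $b=0$, and $\dot b<0$ wherever $b=\frac1{n+1}$. So $b$ stays strictly between these values. Then \eqref{Hform} gives $\theta<1$, and
\begin{equation}\label{thetadot}
\dot\theta=-\theta(1-\theta)\frac{1-nb}b<-\theta(1-\theta).
\end{equation}
Hence $\theta$ decreases strictly to $0$.

Next, $\ddot b+(n+1+\theta)\dot b=-b\dot\theta>0$. So $\dot b\,\exp\int_1^\tau(n+1+\theta)\,d\log\tau$ is strictly increasing. It tends to $0$ as $\tau\to0$, which proves $\dot b>0$ and $B>0$. Thus $b$ has a limit at infinity, and \eqref{system} forces this limit to be $\frac1{n+1}$.

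Finally $B(0)=\frac1{n+2}$, and by \eqref{thetadot}
\[
\dot B=\theta(1-\theta)(1-nb)-(n+\theta)(B-b).
\]
At a point where $B=\frac1n$ we would have $1-nb=\frac{1+\theta}{n+\theta}$ and $(n+\theta)(B-b)=\frac{1+\theta}n$. Then
\[
\dot B=(1+\theta)\Big(\frac{\theta(1-\theta)}{n+\theta}-\frac1n\Big)<0 .
\]
So $B$ never reaches $\frac1n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modelprop}(1)]
The signs of $U'$ and $U''$ are those of $a$ and $b$. As $r\to1$,
\[
-\frac d{dr}\frac1\tau=\frac\lambda{\tau^2}=\frac b{1-\theta}\longrightarrow\frac1{n+1}.
\]
Hence $(1-r)u'\to n+1$ and $(1-r)^2u''\to n+1$. So $u_\delta(s)=u(1-\delta s)-u(1-\delta)$ converges to $-(n+1)\log s$ in $C^2_{loc}(0,\infty)$. Differentiating \eqref{ODE} gives
\[
u_\delta'''=u_\delta''\Big(u_\delta'-(n-1)\Big(\frac{u_\delta''}{u_\delta'}+\frac\delta{1-\delta s}\Big)\Big),
\]
so the convergence holds in $C^\infty_{loc}$. Now $U(1-\delta s)=u(1-\frac\delta2s_\delta)$, where $s_\delta=\frac2\delta(1-\sqrt{1-\delta s})$ converges smoothly to $s$. The statement for $U$ follows.
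\end{proof}

\subsection{The curvature tensor}
The components of $\omega_T$ are $\frac14H_{jk}$. Using $\partial/\partial\eta^j=\sum_cH_{jc}\,\partial/\partial p_c$, we obtain the formula familiar from toric geometry \cite{Abr}:
\[
-16R_{i\bar jk\bar l}=\Phi_{ijkl}-\sum_{c,d}H^{cd}\Phi_{ikc}\Phi_{jld}=\sum_{c,d}H_{jc}H_{ld}\frac{\partial^2H_{ik}}{\partial p_c\,\partial p_d}.
\]
By symmetry we may work at $p=(\tau,0,\dots,0)$, where $H=\operatorname{diag}(\lambda,a,\dots,a)$. In the unitary frame $e_i=2H_{ii}^{-1/2}\partial/\partial\zeta^i$,
\begin{equation}\label{unitary}
-R_{i\bar jk\bar l}=\Big(\frac{H_{jj}H_{ll}}{H_{ii}H_{kk}}\Big)^{1/2}\frac{\partial^2H_{ik}}{\partial p_j\,\partial p_l}.
\end{equation}
Below, Greek indices run from $2$ to $n$.

\begin{lemma}[curvature components]\label{components}
Put $A=1-(n-1)B$ and $D=\theta(\theta b+\dot b)$. Up to the K\"ahler symmetries, the nonzero components are
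\begin{gather*}
-R_{1\bar11\bar1}=A,\qquad -R_{1\bar1\alpha\bar\beta}=B\,\delta_{\alpha\beta},\qquad -R_{1\bar\alpha1\bar\beta}=D\,\delta_{\alpha\beta},\\
-R_{\alpha\bar\beta\mu\bar\nu}=\theta b\,\delta_{\alpha\mu}\delta_{\beta\nu}+b\,(\delta_{\alpha\beta}\delta_{\mu\nu}+\delta_{\alpha\nu}\delta_{\mu\beta}).
\end{gather*}
Moreover $D>0$ and $B-D=(1-\theta)(1-nb)=-b\,\dot\theta/\theta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{components}]
Components with an odd number of Greek indices vanish, by the symmetry $\zeta^\alpha\mapsto-\zeta^\alpha$. At the chosen point, a radial function $F$ has $\partial_\alpha F=0$ and $\partial_\alpha\partial_\beta F=\delta_{\alpha\beta}\dot F/\tau^2$. From \eqref{Hform}, \eqref{adot} and \eqref{ldot} we get
\begin{gather*}
\partial_1\partial_1H_{11}=\frac{d^2\lambda}{d\tau^2}=1-(n-1)B,\qquad
\partial_1\partial_\beta H_{1\alpha}=\delta_{\alpha\beta}\frac{d(b\tau)}{d\tau}=B\,\delta_{\alpha\beta},\\
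\partial_\alpha\partial_\beta H_{11}=(\theta b+\dot b)\,\delta_{\alpha\beta},\qquad
\partial_\beta\partial_\nu H_{\alpha\mu}=\theta b\,\delta_{\alpha\mu}\delta_{\beta\nu}+b\,(\delta_{\alpha\beta}\delta_{\mu\nu}+\delta_{\alpha\nu}\delta_{\mu\beta}).
\end{gather*}
Substitute these in \eqref{unitary}. The formulas extend to $\tau=0$ by continuity. Positivity of $D$ follows from Lemma \ref{mono}. Finally $B-D=(1-\theta)\big((1+\theta)b+\dot b\big)$, and we apply \eqref{system} and \eqref{thetadot}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{modelprop}(2) and (3)]
Write the Hermitian matrix in \eqref{secformula} as $Z=S+\ii\Lambda$, with $S$ real symmetric and $\Lambda$ real skew-symmetric. Let $m=\sum_\alpha S_{\alpha\alpha}$, and let $S^0$ be the trace-free part of $(S_{\alpha\beta})$. Lemma \ref{components} gives
\begin{equation}\label{Qform}
\begin{aligned}
-\mathcal R_T(V,W)={}&A\,S_{11}^2+2B\,S_{11}m+\frac{1-B}{n-1}\,m^2\\
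&+(1+\theta)b\,|S^0|^2+2(B+D)\sum_\alpha S_{1\alpha}^2\\
&+2(B-D)\sum_\alpha\Lambda_{1\alpha}^2+(1-\theta)b\sum_{\alpha,\beta}\Lambda_{\alpha\beta}^2 .
\end{aligned}
\end{equation}
Here we used $b+\frac{(1+\theta)b}{n-1}=\frac{1-B}{n-1}$. By Lemma \ref{mono}, and by $B(0)=\frac1{n+2}$, we have $A>0$ and
\[
A\,\frac{1-B}{n-1}-B^2=\frac{1-nB}{n-1}>0 .
\]
So the first two lines of \eqref{Qform} are positive definite in $S$ at every point. The third line is positive definite in $\Lambda$ when $\tau>0$, since $\theta<1$ and $\dot\theta<0$. It vanishes when $\tau=0$. In particular $\mathcal R_T\le0$.

Suppose that $\mathcal R_T(V,W)=0$ with $V,W$ independent over $\R$. If $Z=0$, then $W$ is a real multiple of $V$, which is excluded. Hence $\tau=0$, that is $\eta=0$, and $S=0$.

Regard $V$ and $W$ as complex linear forms $V(s)=\sum V^js_j$ and $W(s)=\sum W^js_j$ in $s\in\R^n$. Then
\[
s^TSs=-2\operatorname{Im}\big(V(s)\overline{W(s)}\big).
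\]
So $S=0$ means $V\overline W=\overline VW$ in the polynomial ring $\C[s]$. By unique factorization, $V$ is proportional to $W$ or to $\overline V$. In the first case the ratio is real, which is excluded. In the second case $V=e^{2\ii\alpha}\overline V$ for some real $\alpha$, and then $W=e^{2\ii\alpha}\overline W$. Thus $V_0=e^{-\ii\alpha}V$ and $W_0=e^{-\ii\alpha}W$ have real components, that is, they are tangent to $\{\eta=0\}$. This proves (2).

For (3), formula \eqref{biformula} shows that $R(V,\overline V,W,\overline W)\le0$. If equality holds, then $S=0$ for both pairs $(V,W)$ and $(V,\ii W)$. So the imaginary and the real part of the polynomial $V\overline W$ both vanish. Hence $V=0$ or $W=0$.
\end{proof}

\end{document}
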